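\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\of}{\bar s}
\newcommand{\E}{\mathbb E}
\newcommand{\hC}{\widehat C}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\polylog}{polylog}

\title{Asymmetric Streaming Edit Distance\\ with Polylogarithmic Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the asymmetric streaming model, one string of length $n$ can be queried at will and the other is read once from left to right. Farhadi, Hajiaghayi, Rubinstein and Seddighin approximate the edit distance in this model within a factor $O(2^{1/\delta})$ using $\tilde O(n^{\delta})$ memory. With polylogarithmic memory, their method gives only a factor $2^{O(\log n/\log\log n)}$. We give a randomized single-pass algorithm whose approximation factor, memory, and worst-case time per character are all polylogarithmic in $n$. Moreover, the polylogarithmic loss falls only on insertions and deletions. Substitutions are counted within a factor $1+\epsilon$.

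Earlier algorithms replace pieces of the stream by nearby substrings of the stored string, and lose a constant factor at every level of a recursion. We design a different recursion, in which both the accuracy and the expected number of subproblems in memory deteriorate by only a factor $1+O(1/\log n)$ per level.
\end{abstract}

\section{Introduction}

The \emph{edit distance} (\textsf{ED}) of two strings is the least number of single-character insertions, deletions and substitutions that turn one into the other. The textbook dynamic program for it takes quadratic time and linear memory, which is too much for long inputs such as genomes.

Often one of the strings is a stored reference, and the other is produced on the fly. This is the \emph{asymmetric streaming model} of Saks and Seshadhri~\cite{SS13}, which grew out of the asymmetric query model of Andoni, Krauthgamer and Onak~\cite{AKO10}. Farhadi, Hajiaghayi, Rubinstein and Seddighin~\cite{FHRS20} showed that in this model $\tilde O(n^\delta)$ memory suffices for an $O(2^{1/\delta})$ approximation, for every constant $\delta>0$. Cheng, Jin, Li and Zheng~\cite{CJLZ20} made that algorithm run in polynomial time (see also the joint version~\cite{CFH21}). Li and Zheng~\cite{LZ21} replaced $n^\delta$ by $d^\delta$, where $d$ is the distance.

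The usual goal for a streaming algorithm is polylogarithmic memory, and there the exponential dependence on $1/\delta$ dominates. Running the recursion of~\cite{FHRS20} with polylogarithmic branching gives a factor $2^{O(\log n/\log\log n)}$. To our knowledge, nothing better was known for general strings with this much memory. We improve the factor exponentially.

\begin{theorem}\label{thm:main}
There is a single-pass randomized algorithm in the asymmetric streaming model that, with probability at least $1-n^{-10}$, finds a $\polylog n$ approximation of the edit distance. It uses $\polylog n$ bits of memory and $\polylog n$ time per character, both in the worst case.
\end{theorem}

We prove a finer statement, Theorem~\ref{thm:fine}, in which substitutions are charged only $1+\epsilon$ each. It yields a $1+\epsilon$ approximation whenever insertions and deletions make up a sufficiently small, inverse polylogarithmic, fraction of some optimal alignment. The proofs also apply unchanged if equality of characters is replaced by any efficiently testable matching relation, for example one with wildcards, where the triangle inequality used in~\cite{FHRS20} fails.

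The result has three limitations. The algorithm is randomized, whereas those of~\cite{FHRS20,CJLZ20,LZ21} are deterministic. The exponents are large and unoptimized: the factor we prove is $O(\log^{163}n)$. Finally, we do not settle whether a \emph{constant} factor is possible with polylogarithmic memory.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
approximation factor & memory & randomized & reference\\ \hline
$1+\epsilon$ & $\tilde O_\epsilon(\sqrt n)$ & no & \cite{FHRS20,CJLZ20}\\ \hline
$O(2^{1/\delta})$ & $\tilde O(n^\delta/\delta)$ & no & \cite{FHRS20,CJLZ20}\\ \hline
$2^{O(1/\delta)}$ & $(d^\delta/\delta)\polylog n$ & no & \cite{LZ21}\\ \hline
$2^{O(\log n/\log\log n)}$ & $\polylog n$ & no & \cite{FHRS20} with $n^\delta=\log n$\\ \hline
$\polylog n$ & $\polylog n$ & yes & Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\caption{Single-pass algorithms for \textsf{ED} in the asymmetric streaming model.}
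\end{table}

\subsection{Related work}

Polylogarithmic memory was known to suffice for distance to monotonicity, where the stored string has no repeated symbols~\cite{SS13,NS15}. For an additive $\epsilon n$ approximation, Saks and Seshadhri~\cite{SS13} use memory proportional to the largest multiplicity of a symbol. Li and Zheng~\cite{LZ21} prove an $\Omega(n)$ lower bound for exact \textsf{ED} and an $\Omega(1/\epsilon)$ lower bound for a $1+\epsilon$ approximation, over large enough alphabets. When both strings are streamed, there are algorithms whose memory is polynomial in the distance~\cite{CGK16,BZ16}.

With random access to both strings, a $1+o(1)$ approximation is possible in polylogarithmic space and polynomial time~\cite{CJLZ20}. Without a bound on memory, one can get a polylogarithmic~\cite{AKO10} or a constant~\cite{AN20} factor in time $n^{1+\delta}$. Approximation schemes were given recently by Mao and Rubinstein~\cite{MR26} and, in time $n^{1+o(1)}$, by OpenAI~\cite{OAI26}. Charging insertions and deletions more than substitutions was studied by Goldenberg, Kociumaka, Krauthgamer and Saha~\cite{GKKS23}.

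\paragraph{Borrowed ideas.}
We take from~\cite{AKO10} the idea of subsampling a hierarchy of shifted comparisons with polylogarithmic branching. Randomly shifted partitions are standard, see~\cite{Bar96}. Asking how far a given cost reaches, instead of what a given block costs, is the viewpoint of~\cite{Ukk85,LV88}. We also use the dichotomy that either a random candidate is good, or the better candidates are few enough to store. It appears in Clarkson's algorithm for linear programming~\cite{Cla95}, in~\cite{CDGKS18}, and in memory-bounded learning with experts~\cite{PZ23,PR23}. The proof of Claim~\ref{cl:complete} has the shape of Riesz's rising sun argument.

\subsection{Preliminaries}

We write $s[i,j]$ for the substring of $s$ from position $i$ to position $j$, and $\ed$ for edit distance. For an alignment $\mathcal A$, let $\sub(\mathcal A)$ be its number of substitutions and $\ind(\mathcal A)$ its number of insertions and deletions.

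\textbf{Asymmetric streaming model.}
The input consists of an \emph{offline} string $\of$ and an \emph{online} string $s$, fixed in advance, of the same known length $n\ge2$. Characters have $O(\log n)$ bits. The algorithm may query any character of $\of$. It receives $s[t]$ in \emph{step} $t$. \emph{Time} $t$ is the moment after step $t$, and $(u,v]$ denotes the steps $u+1,\dots,v$.

\textbf{Diagonals.}
A \emph{diagonal} is an integer $p$. Put $\mu(t,p)=0$ if $1\le t+p\le n$ and $s[t]=\of[t+p]$, and put $\mu(t,p)=1$ otherwise. Let $g(t,p)=\ed(s[1,t],\of[1,j])$, where $j$ is the element of $\{0,\dots,n\}$ nearest to $t+p$. Thus $g(0,0)=0$ and $g(n,0)=\ed(s,\of)$. For an interval $R$ of diagonals and $u\le t$, define
\[
\Delta_R(u,t)=\max_{p\in R}\big(g(t,p)-g(u,p)\big).
\]
A \emph{track} is a sequence of diagonals $\pi_0,\dots,\pi_n$. The next two observations are proved in Appendix~\ref{app}.

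\begin{obs}\label{obs:delta}
For $u\le v\le t$ we have $\Delta_R(u,t)\le\Delta_R(u,v)+\Delta_R(v,t)$. Also $\Delta_{\{p\}}(t-1,t)\le\mu(t,p)$, and so $\Delta_R(t-1,t)\le1$. If $\emptyset\ne R'\subseteq R$, then $\Delta_R(u,t)\le\Delta_{R'}(u,t)+2|R|$.
\end{obs}

\begin{obs}\label{obs:track}
For every alignment $\mathcal A$ of $s$ and $\of$ there is a track with $\pi_0=0$ such that $\sum_t\mu(t,\pi_t)\le\sub(\mathcal A)+\ind(\mathcal A)$ and $\sum_t|\pi_t-\pi_{t-1}|\le\ind(\mathcal A)$.
\end{obs}

We use the Chernoff bound in the following form. Let $X$ be a sum of independent $[0,1]$-valued variables, $m\ge\E X$ and $0<\lambda\le1$. Then $X-\E X>\lambda m$ and $X-\E X<-\lambda m$ each have probability at most $e^{-\lambda^2m/3}$.

\subsection{Our Technique: Timers and Surveys}

A recursion with polylogarithmic branching $B$ has about $\log n/\log\log n$ levels. We therefore cannot afford to lose even a factor of two per level, in accuracy or in memory.

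Our recursive object is a \emph{timer}. A level-$\ell$ timer watches a region of $B^\ell$ consecutive diagonals. It stays alive only while the region can be traversed within a budget, which is a large polylogarithmic multiple of its width. In the other direction, suppose that some alignment passes through the region. Then the probability that the timer has expired is at most the cost of that alignment divided by the budget, plus a tiny error. This bound must hold with leading constant one.

A timer has $B$ subregions, and its budget is about $B$ times that of the timers one level down, its children. It starts children on about $\sqrt B$ random subregions, waits until they have all expired, and repeats. We call each round a \emph{race}. Jumping between subregions is cheap compared with the budget of a child, so about $B$ races can be paid for.

Random subregions may be much worse than the one that contains the alignment. So in one race we also run a \emph{survey}, which starts a child on \emph{every} subregion. Only about $\sqrt B$ of these outlast the race, and from then on we also race on this shortlist. The survey is attached to a uniformly random one of the first $B$ races. At any fixed step it is therefore running with probability at most $1/B$, and it contributes at most one child in expectation. It can fail in two ways: it can miss the right subregion, or it can come too late. We charge the two failures to disjoint parts of the alignment, which keeps the constant equal to one.

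The races themselves would keep $\sqrt B$ children in memory. However, we need only their \emph{number}, which we estimate by running a fraction of about $1/B$ of them. The difficulty is that a race begins when the previous one ends, and we have not run the previous one. Section~\ref{sec:count} overcomes this by cutting time into segments whose endpoints can be recognized locally.

As a result, the timers running in any one step behave like a nearly critical branching process of logarithmic depth. Its size is polylogarithmic with high probability. This gives the following theorem. Taking $\epsilon=1$ in it gives Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:fine}
For every $\epsilon\in(0,1]$ there are $\Lambda=(\log n/\epsilon)^{O(1)}$ and a single-pass randomized algorithm in the asymmetric streaming model that, with probability at least $1-n^{-10}$, outputs a number $\tilde d$ with
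\[
\ed(s,\of)\;\le\;\tilde d\;\le\;\min_{\mathcal A}\big\{(1+\epsilon)\sub(\mathcal A)+\Lambda\ind(\mathcal A)\big\}.
\]
Its memory and its time per character are $(\log n/\epsilon)^{O(1)}$ in the worst case.
\end{theorem}

\section{Polylogarithmic Approximation for Edit Distance}\label{sec:reduce}

In this section we specify timers and show that they suffice for Theorem~\ref{thm:fine}. Let $H=\lceil\log_2n\rceil+1$, and let $\kappa$ be the least power of two that is at least $10^4H/\epsilon$. Set
\[
\eta=\kappa^{-2},\qquad B=\kappa^{80},\qquad \theta=\frac1{\kappa^4B},\qquad D=\lceil\log_Bn\rceil<H,
\]
\[
\gamma_\ell=2\kappa B^{\ell+1},\qquad b_\ell=(1+8/\kappa)^\ell\gamma_\ell .
\]
In union bounds we use, without comment, that $n^2\kappa^{100}\le e^{\kappa/4}$.

Fix an integer \emph{shift} $z$. For $0\le\ell\le D$, the \emph{level-$\ell$ regions} are the intervals of diagonals $[z+iB^\ell,z+(i+1)B^\ell)$ with $i\in\mathbb Z$. Given a track $\pi$, the \emph{weight} of step $t$ is
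\[
c_t=\mu(t,\pi_t)+\sum_{\ell=0}^{D}\kappa\gamma_{\ell+1}\cdot\mathbf 1[\pi_{t-1}\text{ and }\pi_t\text{ lie in different level-$\ell$ regions}].
\]
We write $c(u,t]=\sum_{u<v\le t}c_v$. By definition,
\begin{equation}\label{eq:stay}
\text{if }c(u,t]<\kappa\gamma_{\ell+1},\text{ then }\pi_u,\dots,\pi_t\text{ lie in one level-$\ell$ region.}
\end{equation}

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\texttt{Timer}\\[2pt]
\textbf{Input:} A level-$\ell$ region $R$, a launch time $u<n$, and the stream $s[u+1],s[u+2],\dots$\\[2pt]
\textbf{Output:} An expiry time $T\in(u,n]\cup\{\infty\}$, announced at time $T$ if it is finite.
\end{minipage}}
\end{center}

A timer \emph{runs} in the steps $(u,T]$, and it is \emph{alive} at time $t\ge u$ if $T>t$. It may launch timers of level $\ell-1$, its \emph{children}, and it may kill them together with their descendants. Every timer uses fresh random bits and receives nothing from its parent after its launch. Its properties below refer to what it would do if its parent never killed it. Its \emph{load} $Z(t)$ is the number of timers, among itself and its descendants, that run in step $t$.

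\begin{definition}\label{def:good}
The level-$\ell$ timers are \emph{good} if the following hold for all $z$, $R$ and $u$.
\begin{enumerate}
\item[(i)] (Soundness.) Except with probability $e^{\ell\kappa-\kappa^2/3}$, we have $\Delta_R(u,t)\le b_\ell$ for all $u\le t\le\min(T,n)$. In that case we call the timer \emph{sound}.
\item[(ii)] (Completeness.) For every track with $\pi_u\in R$ and every $t\in[u,n]$,
\[
\Pr[T\le t]\le c(u,t]/\gamma_\ell+4\ell\eta .
\]
\item[(iii)] (Load.) For every step $t$, we have $\E\, e^{\theta Z(t)}\le e^{2(\ell+1)\theta}$.
\item[(iv)] Apart from its descendants, a timer uses $\kappa^{O(1)}$ bits and $\kappa^{O(1)}$ time per step.
\end{enumerate}
\end{definition}

Note that $4\ell\eta\le1/\kappa$ for $\ell\le D$. Repetition turns (ii) into a high-probability statement.

\begin{claim}\label{cl:amp}
Fix a track. Launch $\kappa^2$ independent good level-$\ell$ timers at time $a$ on the region containing $\pi_a$. The probability that all of them expire by some time $v$ with $c(a,v]<(1-2/\kappa)\gamma_\ell$ is at most $e^{-\kappa}$.
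\end{claim}
\begin{proof}
Let $v\le n$ be the last time with $c(a,v]<(1-2/\kappa)\gamma_\ell$. Each timer expires by time $v$ with probability at most $1-1/\kappa$, and $(1-1/\kappa)^{\kappa^2}\le e^{-\kappa}$.
\end{proof}

\begin{algo}[Approximate-ED]\label{alg:top}
Compute the Hamming distance $\sum_t\mu(t,0)$. In parallel, run $\kappa$ independent repetitions of the following.
\begin{enumerate}
\item Choose $z$ uniformly from $\{0,\dots,B^D-1\}$. Let $R_\ell$ be the level-$\ell$ region containing $0$.
\item For each $0\le\ell\le D$, launch a group of $\kappa^2$ level-$\ell$ timers on $R_\ell$ at time $0$. Whenever the last timer of the current group expires before time $n$, launch a new group. If $m_\ell$ groups are launched in all, then $m_\ell b_\ell$ is a candidate.
\end{enumerate}
Return the minimum of all candidates and the Hamming distance. If more than $\kappa^{10}B$ timers of all levels are ever about to run in one step, abort and return $n$.
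\end{algo}

\begin{theorem}\label{thm:reduce}
If the timers of levels $0,\dots,D$ are good, then Algorithm~\ref{alg:top} satisfies Theorem~\ref{thm:fine} with $\Lambda=\kappa^{163}$.
\end{theorem}
\begin{proof}
The bounds on memory and time follow from (iv) and the abort rule. Step 2 runs at most $\kappa^4$ timers at once and launches at most $n\kappa^4$ in all. By (iii) and Markov's inequality, each of them has $Z(t)>\kappa^6B$ with probability at most $e^{1-\kappa^2}$ for each $t$. By (i), each is unsound with probability at most $e^{-\kappa^2/4}$. So, except with probability $e^{-\kappa}$, there is no abort and all these timers are sound. Then Observation~\ref{obs:delta} gives $\ed(s,\of)\le\Delta_{R_\ell}(0,n)\le m_\ell b_\ell$ for every candidate. The Hamming distance is also at least $\ed(s,\of)$.

For the upper bound, fix a minimizing alignment $\mathcal A$ and its track from Observation~\ref{obs:track}. Put
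\[
c^*=\sub(\mathcal A)+(1+4H\kappa^2B^2)\ind(\mathcal A).
\]
It suffices to show $\tilde d\le(1+\epsilon)c^*$, because $2(1+4H\kappa^2B^2)\le\kappa^{163}$. If $\ind(\mathcal A)=0$ or $c^*\ge n$, the Hamming distance is at most $c^*$ and we are done. Otherwise $\kappa\gamma_0\le c^*<n\le\gamma_D$, so some $\ell\le D$ satisfies $\kappa\gamma_\ell\le c^*<\kappa\gamma_{\ell+1}$.

Diagonals $p$ and $p'$ lie in different level-$j$ regions with probability at most $|p-p'|/B^j$ over $z$. Hence the crossing terms in $c(0,n]$ have total expectation at most $2H\kappa^2B^2\ind(\mathcal A)$, and $c(0,n]\le c^*$ with probability at least $1/2$. Except with probability $2^{-\kappa}$, this holds in some repetition, which we fix. By~\eqref{eq:stay}, the track then stays in $R_\ell$. By Claim~\ref{cl:amp}, except with probability $ne^{-\kappa}$, every level-$\ell$ group that expires spans weight at least $(1-2/\kappa)\gamma_\ell$. Therefore
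\[
m_\ell\le\frac{c^*}{(1-2/\kappa)\gamma_\ell}+1\le(1+4/\kappa)\frac{c^*}{\gamma_\ell},
\qquad\text{and so}\qquad
m_\ell b_\ell\le e^{8H/\kappa}c^*\le(1+\epsilon)c^* .
\]
The total failure probability is at most $e^{-\kappa/2}\le n^{-10}$.
\end{proof}

\section{Counting Races by Sampling}\label{sec:count}

In this section and the next, we fix $1\le\ell\le D$ and a level-$\ell$ region $R$, and we assume that the level-$(\ell-1)$ timers are good. The \emph{subregions} are the $B$ regions of level $\ell-1$ inside $R$. A \emph{child} is a level-$(\ell-1)$ timer on a subregion. Set
\[
h=\kappa^{41},\qquad L=\kappa^6,\qquad L'=\kappa^7,\qquad q=\kappa^{13}/B,\qquad b=b_{\ell-1}+2B^\ell .
\]
Since $b_{\ell-1}\ge2\kappa B^\ell$, we have $b\le(1+1/\kappa)b_{\ell-1}$.

\paragraph{Races and chains.}
A \emph{random race} simultaneously launches $h$ children, on subregions chosen independently and uniformly. For a set $S$ of between $1$ and $h$ subregions, an \emph{$S$-race} simultaneously launches $\kappa^2$ children on each member of $S$. In both cases there are at most $\kappa^{43}$ children, and the race \emph{ends} when the last one expires.

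A \emph{chain of length $m$} on an interval $(a,a']$ launches a race at time $a$. It launches a new race whenever the current one ends before time $a'$, until it has launched $m$ of them. At time $a'$ the chain is stopped and its children are killed. A race is \emph{complete} if it ends by time $a'$. It \emph{covers} the steps from its launch until it ends or is stopped. Suppose that a race launched at time $v$ covers step $t$ and has sound children. One of them runs in step $t$, so Observation~\ref{obs:delta} gives
\begin{equation}\label{eq:race}
\Delta_R(v,t)\le b.
\end{equation}

A \emph{counter} is specified by a start time $u_0$ and a type of race, which is either random or a fixed $S$. We first describe an ideal execution that ignores memory. The real counter runs a small random part of it.

\paragraph{The ideal execution.}
The \emph{dyadic intervals} are the intervals $(u_0+i2^j,u_0+(i+1)2^j]$, with integers $i,j\ge0$, that are contained in $(u_0,n]$. There are at most $2n$ of them, and each step lies in at most $H$. Every subinterval of $(u_0,n]$ is a disjoint union of at most $2H$ of them.

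On each dyadic interval $J$, run a chain $\Gamma_J$ of length $L$. Call $J$ \emph{heavy} if $\Gamma_J$ has $L$ complete races. Call $J$ a \emph{witness} if it is heavy and contains no other heavy dyadic interval. Witnesses are pairwise disjoint, and every heavy interval contains one. Let $u_1<u_2<\cdots$ be their right endpoints. These cut $(u_0,n]$ into \emph{segments} $(u_i,u_{i+1}]$, the last of which ends at $n$.

On each segment, run a further chain of length $L'$, its \emph{main chain}. The races of main chains are called \emph{links}. Different links cover disjoint sets of steps. Let $C(t)$ be the number of links launched strictly before time $t$. Then $C(u_0)=0$ and $C(t)\le C(t+1)\le C(t)+1$. The ideal execution has at most $2nL+n\le3n\kappa^6$ races in all.

\begin{claim}\label{cl:count}
If all children in the ideal execution are sound, then $\Delta_R(u_0,t)\le b\,C(t)$ for all $t\in[u_0,n]$.
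\end{claim}
\begin{proof}
By subadditivity, it suffices to consider a step $t$ of a segment starting at $u_i$ and to show $\Delta_R(u_i,t)\le bm$, where $m$ is the number of links of this segment launched before time $t$. If $m<L'$, these links cover $(u_i,t]$, and we apply~\eqref{eq:race}.

Suppose that $m=L'$. The interval $(u_i,t-1]$ contains no witness, and hence no heavy interval. Split it into at most $2H$ dyadic intervals $J$. Each is covered by the at most $L$ races of $\Gamma_J$. So $\Delta_R(u_i,t)\le2HLb+1\le L'b$.
\end{proof}

\paragraph{Sampling.}
\emph{Mark} each dyadic interval independently with probability $q$. For $i\ge1$, the segment starting at $u_i$ is \emph{sampled} if the witness ending at $u_i$ is marked. The first segment is sampled with probability $q$ by a separate coin, which we count among the marks. Given the ideal execution, the segments are thus sampled independently with probability $q$. A link is sampled if its segment is. Define
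\[
\hC(t)=q^{-1}\cdot\#\{\text{sampled links launched strictly before time }t\}.
\]

\begin{algo}[Counter]\label{alg:counter}
Draw the mark of each dyadic interval at its left endpoint, and run only the following parts of the ideal execution.
\begin{enumerate}
\item Run $\Gamma_J$ for every dyadic $J$ contained in a marked interval. At the right endpoint of a marked interval, if it is a witness, begin a sampled segment.
\item During a sampled segment that began at time $u_i$, run its main chain, and run $\Gamma_J$ for every dyadic $J\subseteq(u_i,n]$. End the segment at time $n$ or at the first right endpoint of such a $J$ that is heavy, whichever comes first. Then kill the chains not required by step~1.
\end{enumerate}
\end{algo}

\begin{claim}\label{cl:impl}
Algorithm~\ref{alg:counter} computes $\hC$ online, with $\kappa^{O(1)}$ bits and time per step apart from its children. It runs children in step $t$ only if $t$ lies in a marked interval or a sampled segment. These children belong to the chains $\Gamma_J$ with $t\in J$ or to the main chain of the segment containing $t$.
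\end{claim}
\begin{proof}
Whether $J$ is a witness depends only on the chains of the dyadic intervals inside $J$. So step~1 detects exactly the marked witnesses, using one flag for each current dyadic interval. By disjointness, the first witness that ends after $u_i$ lies in $(u_i,n]$. Conversely, every heavy interval in $(u_i,n]$ contains a witness. So step~2 ends the segment exactly at $u_{i+1}$. At most $H+1$ chains run at once, and the remaining statements are immediate.
\end{proof}

Call the counter \emph{accurate} if $|\hC(t)-C(t)|\le\eta\max\{B,C(t)\}$ for all $t$. For an accurate counter, $\hC(t)\le2B$ implies $C(t)\le3B$. Hence
\begin{equation}\label{eq:acc}
\min\{C(t),\hC(t)\}\le2B\quad\Longrightarrow\quad|\hC(t)-C(t)|\le3\eta B.
\end{equation}

\begin{claim}\label{cl:acc}
Condition on the ideal execution. The counter is accurate except with probability $2ne^{-\kappa^2/3}$. Moreover, if $C(t)\le B$, then $\E|\hC(t)-C(t)|\le\eta B$.
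\end{claim}
\begin{proof}
The variable $q\hC(t)/L'$ is a sum of independent $[0,1]$-valued terms, one for each segment, and its mean is $qC(t)/L'$. Since $\eta^2qB/L'=\kappa^2$, the Chernoff bound and a union bound over $t$ give the first statement. For the second, $\hC(t)$ has mean $C(t)$ and variance at most $L'C(t)/q\le B^2\kappa^{-6}$.
\end{proof}

\section{Timers with Small Load}\label{sec:timer}

We now build the level-$\ell$ timer on $R$. To attach a \emph{survey} to a random race, we launch, at the same time as the race, one additional child on each of the $B$ subregions. These children have no influence on the race, and they are killed when it ends or is stopped. If the race is complete and ends at time $v$, the survey yields a \emph{shortlist}: the set of subregions whose survey child is alive at time $v$.

\begin{claim}\label{cl:short}
A survey yields a shortlist of more than $h$ subregions with probability at most $e^{-\kappa}$.
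\end{claim}
\begin{proof}
Fix the launch time. Let $f(v)$ be the expected number of survey children that are alive at time $v$, if none is killed. At the launch time $f$ equals $B$. Let $v^*\le n$ be the last time with $f(v^*)>h/2$. Each child of the race is independently alive at time $v^*$ with probability $f(v^*)/B$. So the race ends by time $v^*$ with probability at most $e^{-h^2/(2B)}=e^{-\kappa^2/2}$.

If the race ends later, then every subregion on the shortlist has a survey child alive at time $v^*+1$. The number of such children is a sum of independent indicators with mean at most $h/2$. It exceeds $h$ with probability at most $e^{-h/6}$.
\end{proof}

\begin{algo}[Level-$\ell$ timer on $R$, launched at time $u$]\label{alg:timer}\leavevmode
\begin{enumerate}
\item Start a counter with random races at time $u$, the \emph{base counter}. Its \emph{reading} at time $t$ is its estimate $\hC(t)$.
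\item (Main survey.) Choose $i^*$ uniformly from $\{1,\dots,qB\}$. Attach a survey to the $i^*$-th sampled link of the base counter. Its shortlist, if any, is \emph{due} when that link ends.
\item (Backup surveys.) For each marked interval $J$ of the base counter, choose $i_J$ uniformly from $\{1,\dots,\kappa^{16}\}$. If $\Gamma_J$ launches an $i_J$-th race, attach a survey to it. If $J$ turns out to be a witness, the shortlist is \emph{due} at the right endpoint of $J$.
\item When a shortlist $S$ with $1\le|S|\le h$ is due at time $v$, \emph{spawn} a new counter with $S$-races and start time $v$. If $\hC_S$ is its estimate, its \emph{reading} at time $t$ is $\hC(v)+\hC_S(t)$.
\item At each time, before anything is spawned, \emph{drop} every counter whose reading exceeds $(1+5/\kappa)B$, and kill its children. Dropping the base counter also cancels all surveys and pending shortlists. The timer expires when no counter remains.
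\end{enumerate}
\end{algo}

The backup surveys are needed because a freshly launched chain may do worse than one launched earlier. There can then be many segments but few complete links for the main survey to use.

From now on, $C$ and $\hC$ refer to the base counter, and $C_S$ and $\hC_S$ to a spawned one. For the analysis, we continue the ideal execution and the marks of every counter up to time $n$, even if the counter is dropped. We also attach an ideal survey, with its own random bits, to every race of the base counter. Steps 2 and 3 merely select which of these surveys are run. Given the random bits of all races and surveys, the selection satisfies the following.
\begin{itemize}
\item Any fixed link gets the main survey with probability at most $q\cdot\frac1{qB}=\frac1B$.
\item Any fixed race of a chain $\Gamma_J$ gets a backup survey with probability $\rho:=q\kappa^{-16}=\frac1{\kappa^3B}$.
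\end{itemize}

\begin{obs}\label{obs:few}
The timer starts at most $3\kappa^{13}$ counters.
\end{obs}
\begin{proof}
If a counter is spawned at time $v$, then $\hC(v)\le2B$. Each marked witness that ends before $v$ begins a sampled segment, and so contributes a sampled link to $\hC(v)$. Hence the backup surveys spawn at most $2qB+1=2\kappa^{13}+1$ counters. There are at most two other counters.
\end{proof}

The ideal executions of all counters together thus have at most $9n\kappa^{19}$ races, with at most $9n\kappa^{62}$ children. The launch time and the subregion of each child are determined by random bits other than its own, so Definition~\ref{def:good} applies to it conditionally on those bits.

\begin{claim}[Soundness]\label{cl:sound}
Algorithm~\ref{alg:timer} satisfies Definition~\ref{def:good}(i).
\end{claim}
\begin{proof}
All children of races are sound and all counters are accurate, except with probability
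\[
9n\kappa^{62}e^{(\ell-1)\kappa-\kappa^2/3}+6n\kappa^{13}e^{-\kappa^2/3}\le e^{\ell\kappa-\kappa^2/3}.
\]
Assume this, and let $u<t\le\min(T,n)$. At time $t-1$, some counter has reading at most $(1+5/\kappa)B$. If it was spawned at time $v$, then Claim~\ref{cl:count} and~\eqref{eq:acc} give
\[
\Delta_R(u,t-1)\le b\big(C(v)+C_S(t-1)\big)\le b\,(1+5/\kappa+6\eta)B .
\]
The same final bound holds if it is the base counter. Step $t$ adds at most $1$. Therefore $\Delta_R(u,t)\le(1+6/\kappa)Bb\le(1+8/\kappa)Bb_{\ell-1}=b_\ell$.
\end{proof}

\begin{claim}[Completeness]\label{cl:complete}
Algorithm~\ref{alg:timer} satisfies Definition~\ref{def:good}(ii).
\end{claim}
\begin{proof}
Fix a track with $\pi_u\in R$ and a time $t\in[u,n]$. We may assume that $c(u,t]<\gamma_\ell$. By~\eqref{eq:stay}, the diagonals $\pi_u,\dots,\pi_t$ lie in one subregion $A$. Put
\[
x(a,v)=c(a,v]/\gamma_{\ell-1}\qquad\text{and}\qquad\delta=4(\ell-1)\eta .
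\]
Then $x(u,t)<B$. For $u\le a\le v\le t$, a child launched on $A$ at time $a$ expires by time $v$ with probability at most $x(a,v)+\delta$. Our goal is $\Pr[T\le t]\le x(u,t)/B+\delta+4\eta$.

Let $\mathcal E$ be the event that one of the following occurs in the ideal executions.
\begin{itemize}
\item Some counter is inaccurate.
\item Some shortlist has more than $h$ members.
\item Some $S$-race with $A\in S$ is launched at a time $a$ and ends at a time $v\le t$, where $x(a,v)<1-2/\kappa$.
\end{itemize}
By Claims~\ref{cl:acc}, \ref{cl:short} and~\ref{cl:amp} and a union bound, $\Pr[\mathcal E]\le e^{-\kappa/2}\le\eta$.

Call a time $v\in[u,t]$ \emph{safe} if $C(v)+x(v,t)\le B$. Time $u$ is safe. Let $\tau\le t$ be the last time such that all times in $[u,\tau]$ are safe. Let $\mathcal G$ be the event that $\tau=t$, or that steps 2 and 3, with dropping ignored, select a survey whose shortlist contains $A$ and is due by time $\tau$.

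\medskip
\emph{If $\mathcal G$ holds and $\mathcal E$ does not, then $T>t$.}
Since $C(\tau)\le B$, inequality~\eqref{eq:acc} shows that the base counter is not dropped by time $\tau$. This settles the case $\tau=t$. Otherwise, a counter with $A\in S$ is spawned at a safe time $v$. Put $y=x(v,t)/(1-2/\kappa)$.

In the ideal execution of this counter, at most $y$ complete links end by time $t$, since links are disjoint. At most $y/L$ witnesses end by time $t$, since witnesses are disjoint and each contains $L$ disjoint complete races. In each segment, all links launched before time $t$, except possibly the last, are complete and end by time $t$. Hence
\[
C_S(t)\le y+y/L+1\le x(v,t)+4B/\kappa .
\]
By~\eqref{eq:acc}, the reading of this counter at time $t$ is at most
\[
C(v)+x(v,t)+4B/\kappa+6\eta B\le(1+5/\kappa)B .
\]
Readings never decrease, so the counter has not been dropped by time $t$.

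\medskip
It remains to show that $\mathcal G$ fails with probability at most $x(u,t)/B+\delta+3\eta$. Condition on all races in the ideal execution of the base counter. This fixes its witnesses, its links, $C$ and $\tau$. The marks, the indices $i^*$ and $i_J$, and the survey children remain independent. We may assume that $\tau<t$.

\medskip
\emph{Case 1: at least $\eta B$ witnesses end by time $\tau$.}
Consider the first $\eta B$ of them. Their chains have $\eta BL$ complete races, which cover disjoint parts of $(u,\tau]$. For such a witness $J$, let $p_J$ be the probability that it gets a backup survey whose shortlist contains $A$. Then $p_J\ge\rho\sum(1-\delta-x(a,v))$, where the sum is over the intervals $(a,v]$ covered by the races of $\Gamma_J$. Therefore
\[
\sum_Jp_J\ge\rho\big((1-\delta)\eta BL-B\big)\ge\rho\eta BL/2=\kappa/2 .
\]
These events are independent for different $J$. So $\mathcal G$ fails with probability at most $e^{-\kappa/2}\le\eta$.

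\medskip
\emph{Case 2: fewer than $\eta B$ witnesses end by time $\tau$.}
Let $m=C(\tau)\le B$. Time $\tau+1$ is not safe and $C(\tau+1)\le m+1$, so
\begin{equation}\label{eq:late}
m>B-1-x(\tau,t).
\end{equation}
The main survey is attached to one of the first $m$ links exactly when $i^*\le q\hC(\tau)$. By Claim~\ref{cl:acc}, this has probability
\[
\E\min\{\hC(\tau),B\}/B\ \ge\ m/B-\eta .
\]
Among these $m$ links, all but at most one per segment are complete and end by time $\tau$. So there are at most $\eta B$ exceptions. For any other link, covering $(a,v]$, the shortlist misses $A$ with probability at most $x(a,v)+\delta$, independently of the selection. These intervals $(a,v]$ are disjoint parts of $(u,\tau]$, and each link is selected with probability at most $1/B$. Thus $\mathcal G$ has probability at least
\[
\Big(\frac mB-\eta\Big)-\eta-\frac{x(u,\tau)+\delta m}B
\ \ge\ 1-\frac{x(u,\tau)+x(\tau,t)}B-\delta-3\eta ,
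\]
where we used~\eqref{eq:late}, $m\le B$ and $1/B\le\eta$. Since $x(u,\tau)+x(\tau,t)=x(u,t)$, the claim follows.
\end{proof}

\begin{claim}[Load]\label{cl:load}
Algorithm~\ref{alg:timer} satisfies Definition~\ref{def:good}(iii).
\end{claim}
\begin{proof}
Fix a step $t>u$, and put $\psi=2\ell\theta$ and $\phi=e^\psi-1$. Whatever its launch time and subregion, a child has a load $Z'$ in step $t$ with $\E\,e^{\theta Z'}\le1+\phi$. Suppose that we reveal the random bits of at most $m$ children one by one, and that the launch time and subregion of each are determined before its own bits are revealed. Repeated conditioning then shows that their total load $Y$ in step $t$ satisfies
\begin{equation}\label{eq:mgf}
\E\,e^{\theta Y}\le(1+\phi)^m .
\end{equation}
We ignore dropping, which can only decrease the load.

\medskip
\emph{The base counter and its surveys.}
By Claim~\ref{cl:impl}, each of their children that runs in step $t$ belongs to one of the following groups, some of which may be empty. For group $j$, we give a bound $m_j$ on its size. We also give a bound $p_j$ on the probability that it is switched on, conditional on the random bits of all races and surveys.
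\begin{itemize}
\item Group $0$ consists of all children of the chains $\Gamma_J$ with $t\in J$, and of the main chain of the segment containing $t$. It is on if $t$ lies in a marked interval or a sampled segment. We take $m_0=2\kappa^{50}\ge(HL+L')\kappa^{43}$ and $p_0=\kappa^{-66}\ge(H+1)q$.
\item Group $1$ is the ideal survey of the link that covers step $t$. It is on if it is selected. We take $m_1=B$ and $p_1=1/B$.
\item Groups $2,\dots,H+1$ are the ideal surveys of the races that cover step $t$ in the chains $\Gamma_J$ with $t\in J$. Each is on if it is selected. We take $m_j=B$ and $p_j=\rho$.
\end{itemize}
Let $Y_j$ be the total load of group $j$ in step $t$ if none of its members is killed. Let $I_j$ indicate that the group is on, and put $M=\sum_jm_j\le\kappa B-1$.

Inequality~\eqref{eq:mgf} applies to $Y_0$. Indeed, first reveal the chains $\Gamma_J$ with $t\notin J$. They determine where the segment containing $t$ begins. Then reveal the chains $\Gamma_J$ with $t\in J$, and finally the main chain, each in order of launch. Conditionally on all races, the variables $Y_1,\dots,Y_{H+1}$ are independent, and each satisfies~\eqref{eq:mgf} with $m=B$. Consequently, for every $j$,
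\[
\E\Big[(e^{\theta Y_j}-1)\prod_{i\ne j}e^{\theta Y_i}\Big]\le\big((1+\phi)^{m_j}-1\big)(1+\phi)^{M-m_j}\le m_j\,\phi(1+\phi)^M .
\]
Telescoping the product gives
\[
e^{\theta\sum_jI_jY_j}-1\le\sum_jI_j\,(e^{\theta Y_j}-1)\prod_{i\ne j}e^{\theta Y_i}.
\]
We take expectations, first over the marks and indices, and obtain
\[
\E\,e^{\theta\sum_jI_jY_j}\le1+\phi(1+\phi)^M\sum_jp_jm_j=1+\phi(1+\phi)^M\big(p_0m_0+1+H\rho B\big).
\]

\emph{The spawned counters.}
Condition on the base counter and its surveys. The spawned counters then have fixed start times and shortlists, and they are independent. Each has only a group $0$. By the same computation, each multiplies the exponential moment by at most $1+\phi(1+\phi)^Mp_0m_0$.

\medskip
Finally, the timer itself adds $1$ to the load. By Observation~\ref{obs:few},
\[
\ln\E\,e^{\theta Z(t)}\le\theta+\phi(1+\phi)^M\big(1+H\rho B+3\kappa^{13}p_0m_0\big).
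\]
Here $H\rho B=H\kappa^{-3}\le\eta$ and $3\kappa^{13}p_0m_0=6\kappa^{-3}\le\eta$. Also $\phi(1+\phi)^M\le\psi e^{\psi(M+1)}\le\psi e^\eta$, because $\psi(M+1)\le\kappa\theta\cdot\kappa B=\eta$. Therefore
\[
\ln\E\,e^{\theta Z(t)}\le\theta+(1+4\eta)\,2\ell\theta\le2(\ell+1)\theta .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:timers}
There are good timers of every level $0\le\ell\le D$.
\end{theorem}
\begin{proof}
The level-$0$ timer on $\{p\}$ expires at the $\gamma_0$-th step $t$ after its launch with $\mu(t,p)=1$. It is always sound by Observation~\ref{obs:delta}, and its load is at most $1$. If $\pi_u=p$ and $c(u,t]<\gamma_0$, then the track stays on $p$ by~\eqref{eq:stay}. The timer then sees fewer than $\gamma_0$ mismatches in $(u,t]$, so $T>t$. Hence it is good.

For $\ell\ge1$, use Algorithm~\ref{alg:timer} and induction. Properties (i)--(iii) are Claims~\ref{cl:sound}, \ref{cl:complete} and~\ref{cl:load}. Property (iv) follows from Claim~\ref{cl:impl} and Observation~\ref{obs:few}, since at most $H+1$ surveys are running or pending at once. The exponent in (iv) does not depend on $\ell$.
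\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
Combine Theorems~\ref{thm:reduce} and~\ref{thm:timers}. We only need to fix the order of work within a step. First pass through the tree of timers from the bottom up, and settle all expirations, drops and kills. These do not depend on anything launched at the current time. Then perform the launches from the top down. Every timer created in this way runs in the next step, so the abort rule of Algorithm~\ref{alg:top} bounds the number of timers in memory at all moments. All probabilities used are powers of two, so fair coins suffice.
\end{proof}

\appendix
\section{Omitted proofs}\label{app}

\begin{proof}[Proof of Observation~\ref{obs:delta}]
Subadditivity is immediate from the definition. If $1\le t+p\le n$, then aligning $s[t]$ with $\of[t+p]$ gives $g(t,p)\le g(t-1,p)+\mu(t,p)$. Otherwise $g(t,p)$ and $g(t-1,p)$ refer to the same prefix of $\of$. Deleting $s[t]$ then gives the same inequality, since $\mu(t,p)=1$.

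Lengthening the prefix of $\of$ by one character costs at most one insertion. Shortening it by one character either removes an insertion or turns an aligned pair into a deletion, which also costs at most one. Hence $|g(t,p)-g(t,p')|\le|p-p'|$. Applying this at times $u$ and $t$, with $p\in R$ and $p'\in R'$, proves the last statement.
\end{proof}

\begin{proof}[Proof of Observation~\ref{obs:track}]
Read $\mathcal A$ from left to right. Let $j_t$ be the number of characters of $\of$ consumed just after the operation that consumes $s[t]$. Put $\pi_0=0$ and $\pi_t=j_t-t$. If $s[t]$ is neither substituted nor deleted, then it matches $\of[j_t]$, so $\mu(t,\pi_t)=0$. The difference between the numbers of consumed characters of the two strings changes only at an insertion or a deletion, and then by one. This gives both bounds.
\end{proof}

\end{document}
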